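\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\Nb}{\overline N}

\title{Collision of drops for the two-phase Muskat problem\\ with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two drops moving by Darcy's law and surface tension in a second viscous fluid can collide in finite time. The result holds in three dimensions and in two, for every viscosity ratio. The drops stay convex and arbitrarily close to equal balls, and the film between them vanishes at one point. The same happens to a drop above an impermeable bottom, with gravity. We build an approximate solution that makes contact and find an exact solution near it, by means of a stability estimate that is uniform as the gap closes.
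\end{abstract}

\section{Introduction}

The Muskat problem describes two immiscible incompressible fluids that obey Darcy's law, in a porous medium ($d=3$) or in a Hele-Shaw cell ($d=2$). We consider a drop $\Omega^+(t)$, with boundary $\Gamma(t)$, above the impermeable plane $\{x_d=0\}$. The second fluid fills the rest $\Omega^-(t)$ of the upper half space. In dimensionless form the equations are
\begin{equation}\label{muskat}
\left\{\begin{array}{ll}
v^-=-\nabla p^-,\quad \mu v^+=-\nabla p^+,\quad \dv v^\pm=0&\text{in }\Omega^\pm(t),\\[2pt]
v^+\cdot n=v^-\cdot n=V,\quad p^+-p^-=\kappa+gx_d&\text{on }\Gamma(t),\\[2pt]
v^-_d=0\ \text{ on }\{x_d=0\},\quad v^-\in L^2(\Omega^-(t)).
\end{array}\right.
\end{equation}
Here $n$ is the outer normal of the drop, $V$ is the normal velocity and $\kappa$ is the sum of the principal curvatures. The constant $\mu\ge0$ is the viscosity ratio, and $g$ is the Bond number. The hydrostatic pressures are absorbed in $p^\pm$. If $g=0$, reflection in the plane turns a solution into a pair of drops in $\R^d$.

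For the local theory with surface tension see \cite{ES}, and for the stability of a single drop see \cite{GGHPS}. Our subject is contact between interfaces. Splash singularities, in which regular pieces of the boundary meet across a vacuum, occur for water waves \cite{CCFGG1} and for the one-phase Muskat problem \cite{CCFG}. When a fluid has to be expelled from the gap, the known results go the other way. Gancedo and Strain \cite{GS} proved that two-dimensional Muskat interfaces without surface tension cannot touch while their curvature is bounded. See \cite{FIL} for two ideal fluids and \cite{GG} for contact with the bottom.

With surface tension, the closing of a gap has been studied mostly through the lubrication model $h_t+(hh_{xxx})_x=0$ of \cite{CDGKSZ}. Almgren, Bertozzi and Brenner \cite{ABB} found several finite time singularities of this model by numerical and asymptotic methods, among them a single symmetric pinch point; see also \cite{DDF}. Constantin, Elgindi, Nguyen and Vicol \cite{CENV} proved that, under a large enough imposed pressure, the thickness vanishes in finite or infinite time. Finite time rupture was recently proved for the mobilities $h^n$ with $0<n<1$ \cite{TF}. These works concern one-dimensional models. To our knowledge it has remained open whether contact can occur in the two-phase problem \eqref{muskat}, and whether a film in three-dimensional Darcy flow can rupture at a point.

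We answer both questions. Let $\Sp$ be the unit sphere of $\R^d$.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $\mu\ge0$. Let $k\ge22$ be an even integer and $\alpha=2/k$. There are $T,C,\delta_0>0$ such that, for $0<\delta<\delta_0$ and $|g|\le\delta^{3/2}$, there is a continuous family of axisymmetric, strictly convex surfaces
$$\Gamma(t)=\{e_d+R(\sigma,t)\sigma:\sigma\in\Sp\},\qquad |t|\le T,$$
with the following properties.
\begin{enumerate}
\item For $t\ne0$ it is a smooth solution of \eqref{muskat}.
\item For all $t$ we have $\|R(\cdot,t)-1\|_{C^{2,\alpha}}\le C\delta^{1/2}$.
\item The distance from $\Gamma(t)$ to the plane is $\delta t^k(1+O(|t|^{1/2}))$, and $\Gamma(0)$ meets the plane only at the origin.
\item $\liminf_{t\to0}|t|\,\|\nabla v^-(t)\|_{L^\infty}\ge k$.
\end{enumerate}
In particular, for $g=0$, two drops in $\R^d$ that are smooth and disjoint at time $-T$ collide at time $0$ with bounded curvature.
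\end{theorem}

The Bond number is proportional to the square of the radius. So the theorem applies to sufficiently small drops for any densities and any positive surface tension. It shows that the no-contact principle of \cite{GS} does not survive surface tension.

The plan of the proof resembles that of Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG2}. One first exhibits an approximate solution with the desired change of geometry. One then shows, by an estimate that holds up to the contact, that an exact solution lies close to it. In \cite{CCFGG2} a conformal map separates the colliding arcs and the equation is solved backwards in time. Neither device is available here, because the gap contains fluid and the equation is parabolic. We use instead weights adapted to the thickness of the gap, and we adjust finitely many parameters in the data. The latter is a familiar way of selecting a rate of singularity formation \cite{HV}.

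As motivation only, we note that in a gap of thickness $r^2/2+a(t)$ lubrication theory predicts pressure variations of order $|a'|\log(1/a)$. Bounded curvature should therefore force $a'$ to vanish at the contact, much as in the symmetric singularity of \cite{ABB}.

To state the stability result we write \eqref{muskat} as an equation on $\Sp$. Let $o=-e_d$, and let $\theta$ be the angle from $o$. All functions on $\Sp$ will depend only on $\theta$, and all vector fields will be axisymmetric without swirl. For $d=2$ this means symmetry in the vertical axis. Put
$$R=(1-du)^{1/d}.$$
Then $-V\,d\Gamma=u_t\,d\sigma$, and the drop has the volume of the unit ball when $u$ has mean zero.

Given $f$ of mean zero, let $v_f^\pm$ be the divergence free field of least $L^2$ norm in $\Omega^\pm$ whose flux through $\Gamma$, in the direction $-n$, is $f\,d\sigma$. We require $v_f^-$ to be tangent to the plane. These fields are gradients. Define
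$$\ip{N^\pm(u)f}{\phi}=\int_{\Omega^\pm}v_f^\pm\cdot v_\phi^\pm\,dx,\qquad N=N^-+\mu N^+ .$$
An integration by parts shows that $N(u)f$ is the pressure jump $p^+-p^-$ produced by the flux $f$, up to a constant. Thus \eqref{muskat} is equivalent to
\begin{equation}\label{eq}
N(u)u_t+Lu=Q(u)+g\,y(u)\qquad\text{modulo constants},
\end{equation}
where
$$L=-\Delta_\Sp-(d-1),\qquad Q(u)=\kappa-(d-1)+Lu,\qquad y(u)=1-R\cos\theta .$$
The term $Q$ is quadratic in $u$. The function $u=0$ describes a ball resting on the plane. We will see that $N(\eta)$ has a limit $N_*$ when the constant $\eta$ decreases to $0$.

\begin{theorem}\label{stab}
Let $d,\mu,k,\alpha$ be as above. There is a solution $P$ of
$$N_*P_t+LP=0\quad\text{on }[-\tfrac12,1],\qquad P(o,t)=t^k+O(|t|^{k+1}),$$
and there are $T,C,\delta_0>0$, such that the following holds. If $0<\delta<\delta_0$ and $|g|\le\delta^{3/2}$, there is a function $u$ of mean zero on $\Sp\times[-T,T]$ that is a smooth solution of \eqref{eq} for $t\ne0$ and satisfies
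\begin{gather*}
\|u-\delta P\|_{H^{k+1}(-T,T;H^2)}\le C\delta^{1+1/k},\qquad \sup_t\|u\|_{C^{2,\alpha}}\le C\delta^{1/2},\\
\partial_t^j(u-\delta P)(o,0)=0\quad\text{for }0\le j\le k .
\end{gather*}
\end{theorem}

Theorem \ref{main} follows at once. Since $H^2(\Sp)\subset C^0(\Sp)$, Taylor's formula gives
$$u(o,t)=\delta t^k(1+O(|t|^{1/2})),\qquad u_t(o,t)=k\delta t^{k-1}(1+O(|t|^{1/2})).$$
The $C^2$ bound makes the drop strictly convex. Its lowest point is therefore the point with $\sigma=o$, at height $h(t)=1-R(o,t)=u(o,t)+O(u(o,t)^2)$. Along the axis, $v_d^-$ goes from $0$ to $h'$ over a distance $h$, so $\|\nabla v^-\|_{L^\infty}\ge|h'|/h$.

\begin{remark}
The data satisfy finitely many exact conditions, and we do not claim that the collision persists under perturbations. For $t>0$ our drops separate again; we do not claim that this is the only continuation. We have not tried to optimize the bound $k\ge22$.
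\end{remark}

Section \ref{sN} contains bounds for $N(u)$ and its derivatives that are uniform in the size of the gap. The approximate solution is constructed in Section \ref{sP}, and Theorem \ref{stab} is proved in Section \ref{sS}.

\section{Bounds for $N(u)$}\label{sN}

\subsection{Representation of the domain and weights}

Function spaces are taken on $\Sp$ unless another domain is indicated. The functions on which $N$ acts have mean zero. Its values, and the right-hand sides of our equations, are understood modulo constants.

Fix a small $\varepsilon_0$. We call $u$ \emph{admissible} if $\|u\|_{C^{2,\alpha}}\le\varepsilon_0$ and $a:=u(o)>0$. Its mean need not vanish. Set
$$\ell^2=1-\cos\theta+a .$$
Since $\nabla u(o)=0$, the height of $\Gamma$ is comparable to $\ell^2$. No constant in this section depends on $a$. Because $k>20$, the Sobolev inequality ($H^1\subset L^\infty$ if $d=2$, and $H^1\subset L^4$ if $d=3$) gives
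\begin{equation}\label{sob}
\|\ell^{-10/k}f\|_{L^2}\lesssim\|f\|_{H^1}.
\end{equation}

We use the coordinates $x=e_d+(1-ds)^{1/d}\sigma$. In them $dx=ds\,d\sigma$ and $\Gamma=\{s=u\}$. For a small fixed $c$, the layer
$$\Sigma=\{0\le u-s\le c\ell^2\}$$
lies in $\overline{\Omega^-}$, and balls of radius $2c\ell^2$ centered in $\Sigma$ do not meet the plane. Let $\chi=\chi_0((u-s)/(c\ell^2))$, where $\chi_0$ is smooth, equals $1$ near $0$ and vanishes on $[1/2,\infty)$.

Let $U$ be the part of $\Omega^-$ that lies below the drop at distance $r<1/2$ from the axis. We define $\ell$ on $\Omega^-$ as $(r^2+a)^{1/2}$ in $U$ and as $1$ elsewhere. On $\Sigma$ this is comparable to $\ell(\sigma)$.

A \emph{weight} is a positive function $\omega$ of $\ell$ such that
$$\omega(\ell)\le C(\ell/\ell'+\ell'/\ell)^C\,\omega(\ell').$$
Products of weights are weights. Implicit constants may depend on this $C$. For a function or field, on $\Sp$ or on $\Omega^-$, we put
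$$[f]=\sup_B|f|+\ell^{2\alpha}|f|_{\alpha,B},\qquad \sn{h}=\ell^{-2}[h]+[\nabla h].$$
Here $B$ is the ball of radius $c\ell^2$ about the point under consideration, and $|\cdot|_{\alpha,B}$ is the H\"older seminorm.

\subsection{Estimates for the Leray projector}

Let $\PP$ be the orthogonal projection of $L^2(\Omega^-)$ onto the divergence free fields that are tangent to the boundary. The next lemma is a Saint-Venant principle, proved with Agmon's exponential weights.

\begin{lemma}\label{leray}
Let $G$ be supported in $\operatorname{supp}\chi$, and let $\omega$ be a weight. Then $\|\omega\PP G\|_{L^2}\lesssim\|\omega G\|_{L^2}$. If $[G]\le\omega$ on $\Sigma$, then $[\PP G]\lesssim\omega$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\xi=\int_r^{1/2}\ell^{-2}dr$ in $U$ and $\xi=0$ elsewhere. Let $\psi$ be a function of $\xi$ with $|\psi'|\le\gamma$. The field $z=\PP G$ has the form $r^{2-d}\nabla^\perp\Psi$ in the meridian plane, where $\Psi$ vanishes on the axis, on the plane and on $\Gamma$.

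The vertical segments of $U$ have length comparable to $\ell^2$, and $|\nabla\psi|\le\gamma\ell^{-2}$. The Poincar\'e inequality on these segments gives
$$\|e^\psi r^{2-d}\Psi\nabla\psi\|_{L^2}\lesssim\gamma\|e^\psi z\|_{L^2}.$$
The field $z-G$ is orthogonal to the field with stream function $e^{2\psi}\Psi$. Hence, for a small fixed $\gamma$,
\begin{equation}\label{agmon}
\|e^\psi z\|_{L^2}\lesssim\|e^\psi G\|_{L^2}.
\end{equation}
In $U$ we have $|d(\ell^{-1})/d\xi|\le1$, so $\ell/\ell'\lesssim1+|\xi-\xi'|$. The ratio of two values of a weight is thus bounded by a power of $1+|\xi-\xi'|$. It follows that $\omega$ is comparable to $\sup_{\xi'}\omega(\xi')e^{-\gamma|\xi-\xi'|}$, which has the form $e^\psi$. This proves the first claim.

Now fix $x_0\in\Sigma$ and take $\psi=-\gamma|\xi-\xi(x_0)|$. The part of $\Sigma$ where $\xi$ is within distance one of a given value has volume comparable to $\ell^4(r+\ell^2)^{d-2}$. The ratios of this quantity also grow polynomially in $\xi$, because $r/\ell^2$ has bounded $\xi$-derivative. So \eqref{agmon} gives
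$$\|e^\psi z\|^2_{L^2}\lesssim \big(\omega^2\ell^4(r+\ell^2)^{d-2}\big)(x_0).$$
Let $B$ be the ball of radius $2c\ell^2$ about $x_0$. Its rotations about the axis sweep out a volume comparable to $\ell^4(r+\ell^2)^{d-2}$. By symmetry, the mean of $|z|^2$ on $B\cap\Omega^-$ is $\lesssim\omega(x_0)^2$.

Finally, $G-z=\nabla q$, where $q$ solves $\Delta q=\dv G$ with $(\nabla q-G)\cdot n=0$. After rescaling by $\ell^2$ the boundary is uniformly $C^{1,\alpha}$. The local Schauder estimate for this conormal problem gives the second claim.
\end{proof}

\subsection{Estimates for the derivatives of $N$}

\begin{lemma}\label{der}
Let $u$ be admissible and $j\ge0$. Let $\mathcal T$ be the $j$-th derivative of $N^-(u)f$ with respect to $u$ in the directions $h_1,\dots,h_j$. Let $\omega_0,\dots,\omega_j$ be weights, with $\omega_0$ nondecreasing.
\begin{itemize}
\item[(a)] If $[f]\le\omega_0$ and $\sn{h_i}\le\omega_i$ for all $i$, then
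$$|\nabla\mathcal T|\lesssim\ell^{-1}\omega_0\cdots\omega_j,\qquad \|\mathcal T\|_{L^2}\lesssim\|\omega_0\cdots\omega_j\|_{L^2}.$$
\item[(b)] If $\sn{h_i}\le\omega_i$ for all $i$ and $\omega_1\cdots\omega_j\le M\ell^{-b}$ with $b\ge0$, then $\|\mathcal T\|_{L^2}\lesssim M\|\ell^{-b}f\|_{L^2}$.
\item[(c)] If $[f]\le\omega_0$ and $\sn{h_i}\le\omega_i$ for $i\ge2$, then
$$\|\mathcal T\|_{L^2}\lesssim\big\|(\ell^{-2}|h_1|+|\nabla h_1|)\,\omega_0\,\omega_2\cdots\omega_j\big\|_{L^2}.$$
\end{itemize}
The same statements hold for $N^+$, with $\ell$ replaced by $1$ and with constant weights.
\end{lemma}

\begin{proof}
We first extend the flux. Let $E=\nabla\Delta_\Sp^{-1}f$. In the coordinates $(s,\sigma)$ set
$$v^0_f=\big(\dv_\Sp(\chi E),\,-E\,\partial_s\chi\big).$$
This field is divergence free, is supported in $\Sigma$ and has flux $f\,d\sigma$. It satisfies $|v_f^0|\lesssim|f|+\ell^{-2}|E|$. Moreover, $|E|/\sin\theta$ is bounded by a constant times the average of $|f|$ on the smaller of the two caps determined by $\theta$.

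If $[f]\le\omega_0$, we obtain $|E|\lesssim\ell\omega_0$ and $|\nabla E|\lesssim\omega_0$. For general $f$ we use Hardy's inequality for averages, the monotonicity of $\ell^{-b}$, and the fact that $\Sigma$ has thickness $c\ell^2$. The results are, respectively,
\begin{equation}\label{ext}
[v_f^0]\lesssim\omega_0/\ell,\qquad \|\ell^{-b}v_f^0\|_{L^2(\Omega^-)}\lesssim\|\ell^{-b}f\|_{L^2}.
\end{equation}

For small $h$, the map $\Phi(s,\sigma)=(s+h\chi,\sigma)$ carries the domain $\Omega^-$ of $u$ to that of $u+h$, and is the identity near the plane. We pull back fields by the Piola transform, which preserves fluxes and the divergence condition. The squared $L^2$ norm becomes $\int\mathcal Av\cdot v$, where $\mathcal A=(\nabla\Phi)^T\nabla\Phi/\det\nabla\Phi$. The minimizing field is determined by
$$v-v_f^0\in\operatorname{Ran}\PP,\qquad \PP(\mathcal Av)=0,$$
and $N^-(u+h)f$ is the trace on $\Gamma$ of the potential of $\mathcal Av$. In particular $N^-$ depends smoothly on $h\in C^1$.

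For $J\subset\{1,\dots,j\}$, let $v_J$ and $\mathcal A_J$ be the derivatives at $h=0$ in the directions $h_i$, $i\in J$. We have $\mathcal A_\emptyset=I$. For $J\ne\emptyset$, the matrix $\mathcal A_J$ is supported in $\operatorname{supp}\chi$. It is a sum of products of one factor $\ell^{-2}h_i$ or $\nabla h_i$ for each $i\in J$, with coefficients whose norms $[\cdot]$ are bounded. Put
$$G_\emptyset=v_f^0,\qquad G_J=\sum_{\emptyset\ne J'\subset J}\mathcal A_{J'}v_{J\setminus J'} .$$
Then $v_\emptyset=(I-\PP)G_\emptyset$, and $v_J=-\PP G_J$ for $J\neq\emptyset$. With $G=G_{\{1,\dots,j\}}$, the function $\mathcal T$ is the trace of the potential of $(I-\PP)G$, and
$$\ip{\mathcal T}{\phi}=\int_{\Omega^-}(I-\PP)G\cdot v^0_\phi\,dx .$$
By \eqref{ext}, $\|\mathcal T\|_{L^2}\lesssim\|G\|_{L^2(\Omega^-)}$.

We now use Lemma \ref{leray} and induction on $|J|$. Write $\omega_J=\prod_{i\in J}\omega_i$. In case (a) we get
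\begin{equation}\label{ptw}
[G_J]+[v_J]\lesssim\ell^{-1}\omega_0\,\omega_J\quad\text{on }\Sigma .
\end{equation}
Both claims follow, the second because $\Sigma$ has thickness $c\ell^2$. In case (b) we get, for every weight $\omega$,
$$\|\omega G_J\|_{L^2}+\|\omega v_J\|_{L^2}\lesssim\|\omega\,\omega_Jv_f^0\|_{L^2},$$
and we conclude with \eqref{ext}. In case (c), the bound \eqref{ptw} holds when $1\notin J$. When $1\in J$ we get, for every weight $\omega$,
$$\|\omega G_J\|_{L^2}+\|\omega v_J\|_{L^2}\lesssim\big\|\omega(\ell^{-2}|h_1|+|\nabla h_1|)\,\omega_0\,\omega_{J\setminus\{1\}}\big\|_{L^2(\Sp)} .$$

For $N^+$ we use a layer of fixed thickness inside the drop. The Leray projector of $\Omega^+$ is bounded on $L^2$ and on $C^\alpha$, and the argument is the same.
\end{proof}

\subsection{The limit of contact}

\begin{lemma}\label{star}
The limit $N_*=\lim_{\eta\downarrow0}N(\eta)$ exists in the norm of operators from $H^1$ to $L^2$. If $u$ is admissible and $\|u\|_{C^{2,\alpha}}\le\varepsilon_0/2$, then
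\begin{equation}\label{close}
\|N(u)-N_*\|_{H^1\to L^2}\lesssim a^{1/k}+\|u\|_{C^{2,\alpha}} .
\end{equation}
Both $N=N(u)$ and $N=N_*$ are symmetric and satisfy, for $f$ of mean zero,
\begin{gather}
\|Nf\|_{L^2}\lesssim\ip{Nf}{f}^{1/2}\lesssim\|f\|_{L^2},\qquad |\ip f\psi|\lesssim\|\psi\|_{C^1}\ip{Nf}f^{1/2},\label{forms}\\
\|f\|_{H^1}^2\lesssim\ip{Lf}f+\ip{Nf}f .\label{gard}
\end{gather}
\end{lemma}

\begin{proof}
The first part of \eqref{forms} follows from \eqref{ext}, its analogue in $\Omega^+$, and the Cauchy--Schwarz inequality. For the second, extend $\psi$ to a compactly supported Lipschitz function on $\R^d$ and write $\ip f\psi=\int_{\Omega^-}v_f^-\cdot\nabla\psi$. On functions of mean zero, $L$ is nonnegative and its kernel is spanned by $\cos\theta$. Taking $\psi=\cos\theta$ gives \eqref{gard}.

At the constant function $\eta$ we have $\sn1=\ell^{-2}\le\eta^{1/k-1}\ell^{-2/k}$. By Lemma \ref{der}(b) and \eqref{sob},
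$$\|\partial_\eta N(\eta)\|_{H^1\to L^2}\lesssim\eta^{1/k-1}.$$
This is integrable, so $N_*$ exists. It inherits \eqref{forms} and \eqref{gard}.

Along the path $\lambda u+\eta$, $0<\lambda\le1$, we have $\ell^2=1-\cos\theta+\lambda a+\eta$, and
$$\sn u\lesssim a\ell^{-2}+\|u\|_{C^{2,\alpha}}\lesssim\big(\lambda^{1/k-1}a^{1/k}+\|u\|_{C^{2,\alpha}}\big)\ell^{-2/k}.$$
Apply Lemma \ref{der}(b) and \eqref{sob}, integrate in $\lambda$, and let $\eta\to0$. This gives \eqref{close}.
\end{proof}

\section{The approximate solution}\label{sP}

\subsection{The linear evolution}

Let $I=[-1,1]$. The solutions and right-hand sides of the linear problems below vanish near $t=-1$, and the solutions have mean zero.

\begin{lemma}\label{lin}
There is $\varepsilon_1>0$ with the following property. Let $N(t)$ be a Lipschitz family of symmetric operators on $L^2$ that satisfy \eqref{forms} and \eqref{gard}. Let $B(t):H^1\to H^{-1}$ be Lipschitz in $t$, with $|\ip{Bf}f|\le\varepsilon_1\|f\|_{H^1}^2+C\|f\|_{L^2}^2$. Then, for $G\in L^2(I;H^{-1})$, the equation
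$$Nf_t+Lf+Bf=G$$
has a unique solution $f\in L^2(I;H^1)$. If $G\in H^1(I;H^{-1})$, then $f\in H^1(I;H^1)$. If $B=0$ and $\|N_t\|_{H^1\to L^2}\le\varepsilon_1$, then
\begin{equation}\label{energy}
\|f\|_{L^2(I;H^1)}\le C\|G\|_{L^2(I;H^{-1})},
\end{equation}
where $C$ depends only on the constants in \eqref{forms} and \eqref{gard}.
\end{lemma}

\begin{proof}
Here $Nf_t$ means $(Nf)_t-N_tf$. Galerkin approximations satisfy
$$\tfrac12\tfrac d{dt}\ip{Nf}f+\ip{Lf}f=\ip{G-Bf}f+\tfrac12\ip{N_tf}f .$$
Applying \eqref{forms} to finitely many spherical harmonics gives $\|f\|_{L^2}^2\le\epsilon\|f\|_{H^1}^2+C_\epsilon\ip{Nf}f$ for every $\epsilon>0$. Together with \eqref{gard} and Gronwall's inequality, this yields existence. Under the last hypothesis the term with $N_t$ is absorbed directly by \eqref{gard}, which gives \eqref{energy}.

The same estimate for the differentiated Galerkin system gives the time regularity. For uniqueness, mollify a solution in time. The commutators with $N\partial_t$ and $B$ tend to zero in $L^2(I;H^{-1})$ by Friedrichs' lemma, so the energy estimate applies.
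\end{proof}

\subsection{Prescribing the gap}

For $b\in C_c^\infty((-1,-\frac12);L^2)$, Lemma \ref{lin} and elliptic regularity show that
\begin{equation}\label{lineq}
N_*P_t+LP=b
\end{equation}
has a solution $P\in C^\infty(I;H^2)$. Its norm in $H^{k+1}(I;H^2)$ is bounded by that of $b$ in $H^{k+2}(I;L^2)$. The map
$$\Lambda w=(\Lambda_0w,\dots,\Lambda_kw),\qquad \Lambda_jw=\partial_t^jw(o,0),$$
is continuous on $H^{k+1}(I;H^2)$.

\begin{proposition}\label{control}
There are $b_0,\dots,b_k\in C_c^\infty((-1,-\frac12)\times\Sp)$ such that the corresponding solutions $P_j$ of \eqref{lineq} satisfy $\Lambda_iP_j=\delta_{ij}$.
\end{proposition}

\begin{proof}
Give the functions of mean zero in $H^1$ the inner product $\ip{(L+N_*)f}\phi$. By Lemma \ref{star}, the operator $(L+N_*)^{-1}N_*$ is compact, self-adjoint and positive definite on this space. So there is a basis of eigenfunctions $\varphi_n\in H^2$ with
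$$L\varphi_n=\nu_nN_*\varphi_n,\qquad \ip{N_*\varphi_n}{\varphi_l}=\delta_{nl},\qquad 0\le\nu_n\to\infty .$$

We claim that $\varphi_n(o)\ne0$ for infinitely many $n$. Let $f$ be smooth with mean zero, and write $f=\sum f_n\varphi_n$, where $f_n=\ip{N_*f}{\varphi_n}$. By \eqref{forms},
$$|\ip{(L+N_*)f}\phi|\le C_f\ip{N_*\phi}\phi^{1/2}.$$
Bessel's inequality then gives $\sum(1+\nu_n)^2f_n^2<\infty$. By \eqref{forms} again, the series for $Lf$ converges in $L^2$, so the series for $f$ converges in $H^2$. Hence $f(o)=\sum f_n\varphi_n(o)$. If this sum had only finitely many nonzero values $\varphi_n(o)$, we would get $|f(o)|\lesssim\|f\|_{L^2}$ for all such $f$. That is false, and the claim follows.

Choose $k+1$ eigenfunctions that do not vanish at $o$ and have distinct eigenvalues. Let $\zeta(t)$ vanish near $-1$ and equal $1$ for $t\ge-2/3$. The functions $\zeta e^{-\nu_nt}\varphi_n$ solve \eqref{lineq} with $b=\zeta'e^{-\nu_nt}N_*\varphi_n$. Their images under $\Lambda$ are the vectors $\varphi_n(o)((-\nu_n)^j)_{0\le j\le k}$, which are independent by Vandermonde's determinant. They remain independent if each $N_*\varphi_n$ is replaced by a smooth function close to it in $L^2$. Suitable linear combinations give the $P_j$.
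\end{proof}

The approximate solution of Theorem \ref{stab} is $\delta P$, with $P=k!\,P_k$.

\section{Proof of Theorem \ref{stab}}\label{sS}

\subsection{Norms and frozen domains}

Let $m=k+2$. With all time integrals over $I$, define
\begin{align*}
\|w\|_Z&=\|w\|_{H^m(H^1)}+\|w\|_{H^{m-1}(H^2)},\\
\|w\|_X&=\|w\|_Z+\delta^{1/2}\|w\|_{W^{k-2,\infty}(C^{2,\alpha})},\\
\|F\|_Y&=\|F\|_{H^m(H^{-1})}+\|F\|_{H^{m-1}(L^2)}+\delta^{1/2}\|F\|_{W^{k-2,\infty}(C^\alpha)} .
\end{align*}
Let $X_0$ be the subspace of $X$ where $\Lambda_0w=\dots=\Lambda_{k-1}w=0$. For $w\in X_0$ and $i\le k$,
\begin{equation}\label{jets}
\sup_t\|\partial_t^iw\|_{C^\alpha}\lesssim\|w\|_Z,\qquad |\partial_t^iw(o,t)|\lesssim|t|^{k-i}\|w\|_Z .
\end{equation}

We look for a solution in the set
$$\mathcal K=\{\bar u\in X_0:\ \bar u\text{ has mean zero},\ \|\bar u\|_X\le K\delta,\ \Lambda_k\bar u=k!\,\delta\}.$$
For $K$ large it contains $\delta t^k\cos\theta$. We will choose $K$ first and $\delta$ afterwards. Constants that depend on $K$ are marked by a subscript.

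Every $\bar u\in\mathcal K$ satisfies $|\bar u(o,t)-\delta t^k|\lesssim K\delta|t|^{k+1/2}$. Choose $T=T(K)\le1/4$ so that this error is at most $\delta t^k/2$ for $|t|\le2T$. Let $0\le\vartheta\le1$ be a smooth function of $t$, supported in $(-2T,2T)$ and equal to $1$ on $[-T,T]$. For $0<\eta\le\delta$ put
$$\tilde u=\vartheta\bar u+(1-\vartheta)\delta t^k,\qquad \Nb(t)=N(\tilde u(t)+\eta).$$
Then $\tilde u\in X_0$ and $\|\tilde u\|_X\lesssim_K\delta$. For small $\delta$ the function $\tilde u+\eta$ is admissible, with
$$\delta t^k/2+\eta\le a(t)\le3\delta .$$
From now on $\ell$ refers to this function. By \eqref{close},
\begin{equation}\label{close2}
\|\Nb-N_*\|_{H^1\to L^2}\lesssim_K\delta^{1/k}.
\end{equation}
The parameter $\eta$ keeps the domains regular. The constants in the displayed estimates below do not depend on it.

\subsection{Estimates for the commutators}

We introduce the weights
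$$\rho=\Big(\frac{\delta+\ell^2}{\ell^2}\Big)^{1/k},\qquad \beta=\Big(\frac{\delta}{\delta+\ell^2}\Big)^{1/k}.$$
Each time derivative will cost one power of $\rho$. Since $\delta t^k/2\le\ell^2\lesssim1$,
\begin{equation}\label{rho}
|t|+\ell^{2/k}\lesssim\rho^{-1}\le\delta^{-1/k}\ell^{2/k},\qquad \delta^{1/2}\lesssim\beta\le\min(1,\delta^{1/k}\ell^{-2/k}).
\end{equation}

\begin{lemma}\label{point}
For $w\in X_0$,
\begin{align}
[\partial_t^iw]&\lesssim\rho^{i-k}\|w\|_X&&(0\le i\le k-1),\label{data}\\
\sn{\partial_t^i\tilde u}&\lesssim_K\beta\rho^i&&(1\le i\le k-2).\label{slot}
\end{align}
\end{lemma}

\begin{proof}
Let $i\le k-2$. The gradient of $\partial_t^iw$ vanishes at $o$. Taylor's formula and \eqref{jets} give
$$[\partial_t^iw]\lesssim\min\big(1,\,|t|^{k-i}+\delta^{-1/2}\ell^2\big)\|w\|_X .$$
We have $|t|^{k-i}\lesssim\rho^{i-k}$ and $\min(1,\ell^2/\delta)\lesssim\rho^{-k}$, so \eqref{data} follows. For $i=k-1$, \eqref{jets} gives the bound $(|t|+\ell^\alpha)\|w\|_X$, and $\alpha=2/k$. Finally, applying \eqref{data} to $\tilde u$,
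$$\sn{\partial_t^i\tilde u}\lesssim_K\delta\ell^{-2}\rho^{i-k}+\delta^{1/2}=\beta^k\rho^i+\delta^{1/2}.\qedhere$$
\end{proof}

\begin{lemma}\label{comm}
We have $\|\Nb_t\|_{H^1\to L^2}\lesssim_K\delta^{1/k}$. For $w\in X_0$ of mean zero,
\begin{align}
\big\|\partial_t^i(\Nb w_t)-\Nb\partial_t^{i+1}w\big\|_{L^2(I;L^2)}&\lesssim_K\delta^{1/k}\|w\|_X&&(i\le m),\label{c1}\\
\sup_t\|\partial_t^i(\Nb w_t)\|_{C^\alpha}&\lesssim_K\delta^{-1/k}\|w\|_X&&(i\le k-2).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
The function $\partial_t^i(\Nb w_t)$ is a linear combination of terms
$$\mathcal T=N^{(j)}(\tilde u+\eta)\big[\partial_t^{i_1}\tilde u,\dots,\partial_t^{i_j}\tilde u\big]\,\partial_t^{i_0}w,\qquad i_0+\dots+i_j=i+1,$$
where $N^{(j)}$ is the $j$-th derivative and all indices are at least $1$. This formula is clear for smooth functions. It extends by approximation, using Lemma \ref{der} and $\eta>0$.

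In \eqref{c1} we have $j\ge1$. Each index is at most $m$, and their sum is at most $k+3$. We consider first the contribution of $N^-$. There are three cases.

\emph{All indices are at most $k-2$.} Lemmas \ref{der}(a) and \ref{point}, with \eqref{rho}, give
$$\|\mathcal T\|_{L^2}\lesssim_K\|\beta\rho^3\|_{L^2}\|w\|_X\lesssim\delta^{1/k}\|\ell^{-8/k}\|_{L^2}\|w\|_X\lesssim\delta^{1/k}\|w\|_X .$$

\emph{The index $i_0$ is at least $k-1$.} The other indices add up to at most $4$, and $\beta\rho^4\lesssim\delta^{1/k}\ell^{-10/k}$. Lemma \ref{der}(b) and \eqref{sob} give
$$\|\mathcal T\|_{L^2}\lesssim_K\delta^{1/k}\|\partial_t^{i_0}w\|_{H^1}.$$
The same argument bounds $\Nb_t$.

\emph{Another index, say $i_1$, is at least $k-1$.} Again the others add up to at most $4$. Let $h=\partial_t^{i_1}\tilde u$. We have $\rho^{4-k}\le1$ and
$$\ell^{-2}\rho^{4-k}=\frac{\rho^4}{\delta+\ell^2}\lesssim\delta^{1/k-1}\ell^{-10/k}.$$
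Lemma \ref{der}(c) and \eqref{sob} give $\|\mathcal T\|_{L^2}\lesssim_K\delta^{1/k-1}\|h\|_{H^1}\|w\|_X$. Moreover $\|h\|_{L^2(I;H^1)}\lesssim_K\delta$.

For $N^+$ we use the same three cases with constant weights. Each term contains a derivative of $\tilde u$, and so gains at least a factor $\delta^{1/2}$. This proves \eqref{c1}.

In \eqref{c2} the indices add up to at most $k-1$, so Lemma \ref{point} applies to all of them. For $N^-$, Lemma \ref{der}(a) and \eqref{rho} give
$$|\nabla\mathcal T|\lesssim_K\ell^{-1}\rho^{-1}\|w\|_X\lesssim\delta^{-1/k}\theta^{\alpha-1}\|w\|_X .$$
For $N^+$ they give $|\nabla\mathcal T|\lesssim_K\|w\|_X$. Integrating in $\theta$ proves \eqref{c2}.
\end{proof}

\subsection{Computing the difference with the approximate solution}

Given $F\in Y$ supported in $|t|\le1/2$, and $\mathbf c=(c_0,\dots,c_k)\in\R^{k+1}$, consider
\begin{equation}\label{frozen}
\Nb w_t+Lw=F+\sum_{j=0}^kc_jb_j,\qquad w=0\ \text{ near }t=-1 .
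\end{equation}
By Lemma \ref{lin} this problem has a unique solution. The solution belongs to $X$, with a bound that may depend on $\eta$. To see this, note that for fixed $\eta$ all weights are comparable to constants. Apply Lemma \ref{lin} successively to $\partial_t^iw$, with $B=i\Nb_t$, and use $H^2$ regularity for $L$ after each step. The remaining terms are controlled by Lemma \ref{der}. Derivatives of $\tilde u$ of order at least $k-1$ multiply only derivatives of $w$ of order at most $4$, which by then are known to be bounded in $C^\alpha$. The $C^{2,\alpha}$ bounds follow from Lemma \ref{der}(a) and Schauder's estimate.

Write
$$P_{\mathbf c}=\sum_jc_jP_j,\qquad D=w-P_{\mathbf c}.$$

\begin{proposition}\label{bvp}
There is $C_0$, independent of $K,\delta,\eta$, such that the following holds for $\delta$ small in terms of $K$. For every $F$ as above and every $\lambda\in\R$, there is a unique $\mathbf c$ for which $w\in X_0$ and $\Lambda_kw=\lambda$. It satisfies
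\begin{align}
\|w\|_X+|\mathbf c|&\le C_0(|\lambda|+\|F\|_Y),\label{b1}\\
\|w-\lambda P_k\|_Z&\lesssim_K\delta^{1/k}|\lambda|+\|F\|_Y .\label{b2}
\end{align}
\end{proposition}

\begin{proof}
We first prove the estimates for any solution of \eqref{frozen} that lies in $X_0$. Subtracting the equation for $P_{\mathbf c}$ after $i$ differentiations, we find
\begin{gather*}
\Nb\partial_t^{i+1}D+L\partial_t^iD=G_i,\\
G_i=\partial_t^iF-(\Nb-N_*)\partial_t^{i+1}P_{\mathbf c}-\big(\partial_t^i(\Nb w_t)-\Nb\partial_t^{i+1}w\big).
\end{gather*}
It is essential that the commutator acts on $w$, which vanishes to order $k$ at the contact. Set
$$\mathcal E=C\|F\|_Y+C_K\delta^{1/k}(\|w\|_X+|\mathbf c|).$$
By \eqref{close2} and \eqref{c1}, the quantity $\mathcal E$ bounds $G_m$ in $L^2(I;H^{-1})$, and it bounds $G_i$ in $L^2(I;L^2)$ for $i<m$.

Lemma \ref{comm} allows us to apply \eqref{energy} to $\partial_t^mD$. Since $D$ vanishes near $t=-1$, this gives $\|D\|_{H^m(H^1)}\lesssim\mathcal E$. For $i<m$ we use $L\partial_t^iD=G_i-\Nb\partial_t^{i+1}D$, the bound \eqref{forms} and elliptic regularity. We obtain
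\begin{equation}\label{Dest}
\|D\|_Z\lesssim\mathcal E .
\end{equation}
Next, Schauder's estimate for $L$, applied to the time derivatives of \eqref{frozen}, and \eqref{c2} give
$$\delta^{1/2}\|w\|_{W^{k-2,\infty}(C^{2,\alpha})}\lesssim\|F\|_Y+\delta^{1/2}(|\mathbf c|+\|w\|_Z)+C_K\delta^{1/2-1/k}\|w\|_X\lesssim\mathcal E .$$
Therefore $\|w\|_X\lesssim|\mathbf c|+\mathcal E$. By Proposition \ref{control},
\begin{equation}\label{cest}
\mathbf c=\Lambda w-\Lambda D,\qquad |\Lambda D|\lesssim\mathcal E .
\end{equation}
So $\|w\|_X+|\mathbf c|\lesssim|\Lambda_kw|+\mathcal E$, with a constant independent of $K$. For small $\delta$ we absorb the second term of $\mathcal E$ and obtain \eqref{b1}. Then \eqref{Dest} and \eqref{cest} give \eqref{b2}.

The map $\mathbf c\mapsto\Lambda w$ is affine from $\R^{k+1}$ to itself. By \eqref{b1} with $F=0$ and $\lambda=0$, its linear part is injective. Hence it is bijective.
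\end{proof}

\subsection{The exact solution}

For $\bar u\in\mathcal K$ put $F=\vartheta\,(Q(\bar u)+g\,y(\bar u))$. We claim that
\begin{equation}\label{Fest}
\|F\|_Y\lesssim_K\delta^{3/2}.
\end{equation}
The gravity term is $O_K(|g|)$. For the other term, write the area of $\Gamma$ as $\int_\Sp\mathcal L(u,\nabla u)\,d\sigma$. Then $\kappa=\dv\mathcal L_{\nabla u}-\mathcal L_u$, so
$$Q(u)=\dv Q_1(u,\nabla u)+Q_0(u,\nabla u),$$
where $Q_0$ and $Q_1$ are smooth and vanish to second order at zero.

A time derivative of order $i\le m$ of $Q_0$ or $Q_1$ is a sum of products. Each has at least two factors $\partial_t^l(\bar u,\nabla\bar u)$, with $l\ge0$, and at most one factor has $l>k-2$. The factors with $l\le k-2$ are $O_K(\delta^{1/2})$ in $L^\infty(I;C^{1,\alpha})$. The factor of highest order is $O_K(\delta)$ in $L^2(I;L^2)$, and also in $L^2(I;H^1)$ if $i<m$. This bounds the first two parts of the $Y$ norm by $C_K\delta^{3/2}$. The third is at most $\delta^{1/2}\cdot C_K\delta$, and \eqref{Fest} follows.

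Let $\mathcal M\bar u$ be the function $w$ of Proposition \ref{bvp}, for this $F$ and $\lambda=k!\,\delta$. Fix $K\ge2C_0k!$ large enough that $\mathcal K$ is nonempty. By \eqref{b1} and \eqref{Fest}, $\mathcal M$ maps $\mathcal K$ to itself when $\delta$ is small.

The set $\mathcal K$ is convex and compact in $C^1(I;C^2)$, by the Arzel\`a--Ascoli theorem and the lower semicontinuity of the norms. The map $\mathcal M$ is continuous in this topology. Indeed, if $\bar u_n\to\bar u$, then the operators $\Nb$ converge on $L^2$ uniformly in $t$, because $\eta>0$. The functions $F$ converge in $C(I;L^2)$. The pairs $(w_n,\mathbf c_n)$ are bounded, and every limit point solves \eqref{frozen} with the prescribed value of $\Lambda$. That solution is unique.

Schauder's theorem gives a fixed point $u^\eta\in\mathcal K$. On $[-T,T]$ we have $\vartheta=1$ and $b_j=0$, so
$$N(u^\eta+\eta)u^\eta_t+Lu^\eta=Q(u^\eta)+g\,y(u^\eta).$$
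Let $\eta\to0$ along a subsequence for which $u^\eta\to u\in\mathcal K$ in $C^1(I;C^2)$. For $0<|t|\le T$ we have $u(o,t)\ge\delta t^k/2>0$, so $N$ is continuous at $u(t)$ and $u$ solves \eqref{eq}.

The definition of $\mathcal K$ gives the $C^{2,\alpha}$ bound and $\Lambda u=\delta\Lambda P$. From \eqref{b2} and \eqref{Fest} we get $\|u-\delta P\|_Z\lesssim\delta^{1+1/k}$. It remains to check smoothness.

\subsection{Smoothness away from the contact}

This is a standard parabolic bootstrap. On compact subintervals of $\{0<|t|<T\}$ all weights are comparable to constants. Suppose that, locally in time,
$$u\in H^i(H^1)\cap H^{i-1}(H^2)\cap W^{i-4,\infty}(C^{2,\alpha})$$
for some $i\ge m$. This is known for $i=m$. The function $f=\partial_t^iu$ satisfies
$$N(u)f_t+Lf+Bf=G,$$
where $B$ collects the remaining terms that contain $f$. It is the sum of $-Q'(u)$, which is small from $H^1$ to $H^{-1}$, and of operators bounded from $H^1$ to $L^2$. So $B$ satisfies the hypotheses of Lemma \ref{lin}.

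Each term of $G$ or $G_t$ has at most one factor of order greater than $i-4$. Lemma \ref{der} therefore shows that $G\in H^1(H^{-1})\cap L^2(L^2)$ locally. The equation also gives $N(u)f\in H^1(H^{-1})$. We may thus apply Lemma \ref{lin} to $\zeta(t)f$, where $\zeta$ is any cutoff, and we find $f\in H^1(H^1)$ locally.

Elliptic regularity for the linearized mean curvature operator gives $f\in L^2(H^2)$. Schauder's estimate for that operator, applied to time difference quotients of $\partial_t^{i-4}u$, gives $u\in W^{i-3,\infty}(C^{2,\alpha})$. The terms coming from $N$ involve only the $C^{1,\alpha}$ norm of these quotients and are absorbed by interpolation. This closes the induction on $i$.

Finally, suppose that all time derivatives of $u$ lie in $C^{j,\alpha}$, with $j\ge2$. By the Schauder theory for the Neumann problem, so do those of $N(u)u_t$, and hence those of $\kappa$. Thus all time derivatives of $u$ lie in $C^{j+2,\alpha}$. It follows that $u$ is smooth for $0<|t|<T$. After decreasing $T$, the proof of Theorem \ref{stab} is complete. \qed

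\end{document}
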